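\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,relsize,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand\Cpx{{\mathbb C}}
\newcommand\Bb{{\mathbb B}}
\newcommand\Fc{{\mathcal F}}
\newcommand\Ec{{\mathcal E}}
\newcommand\Gc{{\mathcal G}}
\newcommand\Dc{{\mathcal D}}
\newcommand\LF{L\mathbb F}
\newcommand\ess{{\mathrm{ess}}}
\newcommand\fp{\mathop{\mathlarger{\mathlarger{\mathlarger{*}}}}}

\begin{document}

\title[Free products and rescalings]{Free products and rescalings of arbitrary tracial von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every von Neumann algebra $B$ with a semifinite trace we attach a II$_1$ factor $\Fc(B)$, so that direct sums become free products and scaling the trace becomes rescaling. These factors include all non-trivial tracial free products that are factors, and the family $\Fc_{s,r}(A)$ that Dykema and Zhao built from a self-symmetric algebra $A$. We give a complete isomorphism invariant for $\Fc(B)$ when no corner of $B$ is a full II$_1$ factor. This classifies all the $\Fc_{s,r}(A)$, and all factorial free products of amenable tracial algebras, separable or not. For amenable $B$ with $\sigma$-finite center, we also determine the terms of every free product decomposition of $\Fc(B)$, up to taking free products with $\LF_\infty$.
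\end{abstract}

\maketitle

\section{Introduction}

The interpolated free group factors $\LF_r$, $1<r\le\infty$, of Dykema \cite{IFGF} and R\u adulescu \cite{Rad94} are closed under rescalings and free products. Dykema showed in \cite{FDIM} that, apart from type I summands, they account for all free products of two separable amenable tracial von Neumann algebras. Their isomorphism problem was recently settled by OpenAI \cite{OAI} (see also Shlyakhtenko \cite{Sh26}):
\begin{equation}\label{eq:OAI}
\LF_r\cong\LF_\infty\qquad(1<r<\infty).
\end{equation}

Non-separable algebras behave differently. Boutonnet, Drimbe, Ioana, and Popa \cite{BDIP} used a numerical invariant, the sans-rank, to distinguish the free powers $A^{*n}$ of a diffuse non-separable abelian algebra $A$. Dykema and Zhao \cite{DZ} then computed the rescalings of these factors. They call a tracial algebra $A$ \emph{self-symmetric} if, for each $0<t<1$, it is the direct sum of two copies of itself with weights $t$ and $1-t$. For such $A$ they interpolate the factors $A^{*n}*\LF_r$ by a family $\Fc_{s,r}=\Fc_{s,r}(A)$ satisfying
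\begin{equation}\label{eq:DZ}
(\Fc_{s,r})^t\cong\Fc_{\frac st,\frac{s+r-1}{t^2}-\frac st+1},
\qquad
\Fc_{s,r}*\Fc_{s',r'}\cong\Fc_{s+s',r+r'},
\end{equation}
and they deduce that $A^{*\infty}$ has fundamental group $\mathbb R_+^*$. By \eqref{eq:OAI}, the parameter $r$ can now be ignored.

We address three questions that remain. What replaces \eqref{eq:DZ} for arbitrary algebras? Which of the resulting factors are isomorphic? Do they have free product decompositions besides those given by the addition formula? The answers use traces that are not normalized.

\begin{defi}\label{def:main}
A \emph{weighted algebra} is a von Neumann algebra $B$ with a specified normal faithful semifinite trace $T$. For $c>0$ we write $cB$ for $(B,cT)$. Corners carry the restricted trace, and direct sums carry the sum of the traces.
\begin{enumerate}[(i)]
\item $B$ and $C$ are \emph{stably isomorphic}, written $B\sim C$, if there is a trace-preserving isomorphism $eBe\cong fCf$ for some projections $e,f$ of central support one.
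\item The \emph{essential part} $B_\ess$ is the largest direct summand of $B$ that has no non-zero separable amenable corner.
\item $B$ is \emph{nowhere full} if every corner of $B$ that is a II$_1$ factor has property $\Gamma$.
\item $\kappa(B)$ is the least infinite cardinal $\kappa$ such that the center of $B$ is a direct sum of at most $\kappa$ many $\sigma$-finite algebras.
\end{enumerate}
\end{defi}

\begin{rem}
All amenable algebras are nowhere full. So are all algebras with diffuse center, and in particular all self-symmetric ones. The essential part of a tracial algebra is what remains after its largest separable amenable summand is removed.
\end{rem}

For every weighted algebra $B$ we define a II$_1$ factor $\Fc(B)$, which is $B*\LF_\infty$ when $T(1)=1$. We prove (Theorem \ref{thm:calculus}) the rescaling and addition formulas
\begin{equation}\label{eq:main}
\Fc(B)^t\cong\Fc(t^{-1}B),\qquad
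\fp_{i\in I}\Fc(B_i)\cong\Fc\Big(\bigoplus_{i\in I}B_i\Big)
\end{equation}
for all $t>0$ and all non-empty families of non-zero weighted algebras. Whenever a free product of two or more tracial algebras $A_i\ne\Cpx$ is a factor, we obtain (Theorem \ref{thm:allfree})
\begin{equation}\label{eq:allfree}
\Big(\fp_{i\in I}A_i\Big)^t\cong\Fc\Big(t^{-1}\bigoplus_{i\in I}A_i\Big)\qquad(t>0).
\end{equation}
For self-symmetric $A$ we have $\Fc_{s,r}(A)\cong\Fc(sA)$, and \eqref{eq:main} reduces to \eqref{eq:DZ}.

Our main result (Theorem \ref{thm:class}) is that, for nowhere full $B$ and $C$,
\begin{equation}\label{eq:class}
\Fc(B)\cong\Fc(C)\quad\Longleftrightarrow\quad B_\ess\sim C_\ess\ \text{ and }\ \kappa(B)=\kappa(C).
\end{equation}
This classifies the factors $\Fc_{s,r}(A)$ as $s$, $r$ and $A$ all vary, with no further assumption on $A$. It also classifies factorial free products of arbitrary amenable algebras, and in the abelian case the invariant is an explicit list of numbers. Among nowhere full algebras, it shows exactly how much of self-symmetry is needed for \eqref{eq:DZ}. Without self-symmetry, the fundamental group of $A^{*\infty}$ can be any countable subgroup of $\mathbb R_+^*$, even for amenable $A$.

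We also prove a converse to the addition formula (Theorem \ref{thm:converse}). If $B$ is amenable with $\sigma$-finite center and $\Fc(B)\cong\fp_jP_j$ for \emph{arbitrary} tracial algebras $P_j\neq\Cpx$, then there is a decomposition $B=\bigoplus_jB_j$ with
\[
P_j*\LF_\infty\cong\Fc(B_j)\qquad\text{for all }j.
\]

We comment on the closest earlier work. Rescalings of free products of II$_1$ \emph{factors} were computed by Dykema and R\u adulescu \cite{DR00}, and our proof of \eqref{eq:main} uses Dykema's free subproducts \cite{Dyk02}. The exchange of direct sums for free products appears in Proposition 4.9 and Theorem 4.11 of \cite{DZ}; see also Example 2.6 of \cite{Ma}. Kurosh-type theorems for free products of separable non-amenable factors are due to Ozawa \cite{Oz06}, Ioana, Peterson, and Popa \cite{IPP}, Peterson \cite{Pe09}, and Houdayer and Ueda \cite{HU}. Ma \cite{Ma} recently proved one for factors without separable masas. In \eqref{eq:class} the algebras may have any center, and the amenable ones may have separable masas. The isomorphism \eqref{eq:OAI} is used only to identify free products and the $\Fc_{s,r}(A)$ with factors $\Fc(B)$. Theorems \ref{thm:calculus}, \ref{thm:class} and \ref{thm:converse} do not depend on it.

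\section{Background and Notation}

\subsection{Conventions}\label{ss:conv}
A tracial algebra is a weighted algebra whose trace, denoted $\tau$, is a state. Separable means having separable predual. An element is \emph{centered} if it has trace zero. We write $E_N$ for the trace-preserving conditional expectation onto $N\subset M$, and $M\ominus N$ for its kernel. If $0<T(1)<\infty$, then $\overline B=T(1)^{-1}B$. If $T(1)<1$, then $B^+$ is $B\oplus\Cpx$ with the tracial state extending $T$; if $T(1)=1$, then $B^+=B$. The symbol $\infty$ in $\LF_\infty$ and $A^{*\infty}$ means $\aleph_0$.

Every countable subset of a free product $\fp_jM_j$ lies in $\fp_jN_j$ for some separable subalgebras $N_j\subset M_j$, all but countably many equal to $\Cpx$. For any subalgebras $N_j\subset M_j$, the restriction of $E_{M_j}$ to $\fp_jN_j$ is $E_{N_j}$.

\subsection{Frames}
A \emph{frame} of a weighted algebra $B$ is a family $(e_i)_{i\in I}$ of non-zero projections of finite trace whose central supports $z(e_i)$ are orthogonal with sum one. Frames exist by Zorn's lemma, and if $B$ is diffuse the traces $T(e_i)$ can be kept below any given positive number. For every frame, $\kappa(B)=\max(|I|,\aleph_0)$.

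By the comparison theorem, two projections with the same central support have equivalent subprojections with that central support. Hence $\sim$ is an equivalence relation. The unit of $B_\ess$ is the complement of the join of all $e$ for which $eBe$ is separable and amenable. Thus $B_\ess$ is diffuse, and the complementary summand has a frame consisting of such projections $e$.

\subsection{Free group factors}
We use $(\LF_\infty)^t\cong\LF_\infty$ for all $t>0$ (see \cite{IFGF,Rad94}) and the following part of Theorems 3.6 and 4.6 of \cite{FDIM}.

\begin{thm}\label{thm:fdim}
Let $D_1,D_2\neq\Cpx$ be separable amenable tracial algebras, not both two-dimensional. Then $D_1*D_2=\LF_r\oplus F$, where $r>1$ and $F$ is finite-dimensional or zero. The unit of each simple summand of $F$ lies under $z_1\wedge z_2$, for some central projections $z_k\in D_k$ with $D_kz_k\cong M_{n_k}(\Cpx)$ and $\tau(z_1)/n_1^2+\tau(z_2)/n_2^2>1$.
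\end{thm}

In particular $D*\LF_\infty\cong\LF_\infty$ for every separable amenable $D$. Two unital trace-preserving embeddings of an atomic algebra into a II$_1$ factor are unitarily conjugate. Therefore every unital inclusion $D\subset\LF_\infty$ with $D$ atomic is isomorphic to $D\subset D*\LF_\infty$.

\subsection{Amalgamated free products}\label{ss:afp}
These are taken with respect to trace-preserving expectations, the trace being semifinite on the amalgam. We use two standard rules.
\begin{enumerate}[(a)]
\item If $D\subset G\subset R$ and $D\subset Z_j$, then the free product over $G$ of $R$ and the algebras $G*_DZ_j$ is the free product over $D$ of $R$ and the $Z_j$.
\item If $M$ is the free product over $D$ of the $M_j$, and $e\in D$ has central support one in $D$, then $eMe$ is the free product over $eDe$ of the $eM_je$.
\end{enumerate}
In (b), freeness is inherited. Generation follows by inserting $1=\sum v_kv_k^*$ between letters, where $v_k\in D$ and $v_k^*v_k\le e$.

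\subsection{Intertwining}
Let $M$ be tracial, and let $P\subset pMp$ and $N\subset M$ be von Neumann subalgebras. Following Popa \cite{Po06} (see also Theorem 2.1 of \cite{BDIP}), write $P\prec_MN$ if there are projections $e\in P$, $f\in N$, a unital normal $*$-homomorphism $\theta:ePe\to fNf$, and a non-zero partial isometry $v\in fMe$ with $\theta(x)v=vx$ for $x\in ePe$. This fails exactly when some net of unitaries $u_n\in P$ satisfies $\|E_N(xu_ny)\|_2\to0$ for all $x,y\in M$.

\begin{thm}[see Theorem 1.1 of \cite{IPP}]\label{thm:IPP}
Let $M=\fp_jM_j$, let $Q\subset qM_iq$ be diffuse, and let $x\in qM$ satisfy $Qx\subset\sum_{m=1}^nx_mM_j$ for some $x_1,\dots,x_n\in M$. Then $x\in M_i$ if $i=j$, and $x=0$ if $i\ne j$. In particular, $Q'\cap qMq\subset M_i$.
\end{thm}

Suppose $P$ is diffuse and $P\prec_MM_j$. Applying this theorem to $\theta(ePe)$ gives $vv^*\in M_j$. So there are a projection $e\in P$ and a partial isometry $v\ne0$ with
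\begin{equation}\label{eq:corner}
v^*v\in(ePe)'\cap eMe,\qquad v(ePe)v^*\subset M_j.
\end{equation}

\begin{thm}[see Theorem 6.3 of \cite{Io15}]\label{thm:Ioana}
Let $N=N_1*N_2$ be separable and let $\omega$ be a free ultrafilter on $\mathbb N$. If $0\neq Q\subset qNq$ has no amenable summand and $Q'\cap(qNq)^\omega$ is diffuse, then $Q\prec_NN_1$ or $Q\prec_NN_2$.
\end{thm}

\section{Well-definedness and properties of \texorpdfstring{$\Fc(B)$}{F(B)}}

We start with compression by a projection of central support one.

\begin{lemma}\label{lem:full}
Let $A$ be tracial, let $e\in A$ be a projection of central support one, and let $\kappa$ be an infinite cardinal. Then
\[
(A*\LF_\kappa)^{\tau(e)}\cong\overline{eAe}*\LF_\kappa.
\]
In particular, $(\LF_\kappa)^t\cong\LF_\kappa$ for all $t>0$.
\end{lemma}

\begin{proof}
For $k\ge1$, let $z_k$ be the spectral projection of the center-valued trace of $e$ for the interval $(\frac1{k+1},\frac1k]$. Then $z_k$ is the orthogonal sum of $ez_k$, of $k-1$ projections equivalent to $ez_k$, and of a remainder equivalent to a subprojection of $ez_k$. Partial isometries implementing these equivalences generate, with $ez_k$, a finite-dimensional algebra $D_k$ with unit $z_k$. So $D=\bigoplus_kD_k$ is an atomic unital subalgebra of $A$ in which $e$ has central support one.

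Now $A*\LF_\kappa$ is the free product over $D$ of $A$ and $\kappa$ copies of $D*\LF_\infty$. Since $e(D*\LF_\infty)e\cong\LF_\infty$, this corner is isomorphic over $eDe$ to $\overline{eDe}*\LF_\infty$. Rules (b) and (a) of Section \ref{ss:afp} give the formula. For the last assertion take $A=\LF_\infty$.
\end{proof}

The next definition is a form of the free subproduct of \cite{Dyk02}, in which we allow the base to have a center.

\begin{defi}
Let $N\subset M$ be tracial algebras, let $p_i\in N$ be non-zero projections, and let $B_i\subset p_iMp_i$ be von Neumann subalgebras with units $p_i$, weighted by the trace of $M$. A \emph{reduced word} is a product $x_0b_1x_1\cdots b_nx_n$ with $n\ge1$, $x_k\in N$, and $b_k\in B_{i_k}$ centered, such that $\tau(p_{i_k}x_k)=0$ whenever $0<k<n$ and $i_k=i_{k+1}$. We write
\[
M=N[B_i:i\in I]
\]
if $N$ and the $B_i$ generate $M$ and all reduced words are centered.
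\end{defi}

Algebras $B_i=\Cpx p_i$ may be added to or omitted from the list at will.

\begin{lemma}\label{lem:sub}
\begin{enumerate}[(i)]
\item Let $M=N[B_i:i\in I]$ and $M'=N'[B_i':i\in I]$, where $N\cong N'$ are II$_1$ factors and $B_i\cong B_i'$ as weighted algebras. Then some isomorphism $M\to M'$ carries each $B_i$ onto a unitary conjugate of $B_i'$.
\item If $M=N[B_i:i\in I]$ and a projection $q\in N$ dominates every $p_i$, then $\overline{qMq}=\overline{qNq}\,[\tau(q)^{-1}B_i:i\in I]$.
\item Let $A=\bigoplus_lM_{n_l}(\Cpx)\otimes B_l$ be tracial, let $D=\bigoplus_lM_{n_l}(\Cpx)\otimes1$, and identify $B_l$ with $e_{11}\otimes B_l$. Then $A=D[B_l:l]$.
\item If $M_\alpha=N_\alpha[B_i:i\in I_\alpha]$ for each $\alpha$, then $\fp_\alpha M_\alpha=(\fp_\alpha N_\alpha)[B_i:i\in\bigsqcup_\alpha I_\alpha]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Conjugating each $B_i'$ by a unitary of $N'$ does not change the set of reduced words. So we may assume that an isomorphism $N\to N'$ sends each $p_i$ to $p_i'$. Consider any product $x_0b_1\cdots b_nx_n$. Subtract a multiple of $p_{i_k}$ from each $b_k$ to center it, and a scalar from $x_k$ when $i_k=i_{k+1}$. This writes the product as a reduced word plus products with smaller $n$. By induction, its trace is determined by $N$, the $p_i$ and the weighted algebras $B_i$. Hence the given isomorphisms extend to $M$.

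(ii) Multiplying a word by $q$ on both sides has the same effect as replacing every $x_k$ by $qx_kq$.

(iii) We have $p_lDp_m=\delta_{lm}\Cpx p_l$. So reduced words with $n\ge2$ vanish, and those with $n=1$ are centered.

(iv) Take a reduced word and let $i_k\in I_{\alpha_k}$. By normality we may assume that the $x_k$ lie in the algebraic free product of the $N_\alpha$. For $0<k<n$, expand $x_k$ as a sum of terms $ywy'$. Here $y\in N_{\alpha_k}$, $y'\in N_{\alpha_{k+1}}$, and $w$ is a possibly empty alternating product of centered elements that neither begins in $N_{\alpha_k}$ nor ends in $N_{\alpha_{k+1}}$. When $\alpha_k=\alpha_{k+1}$, collect the terms with empty $w$ into the single term $E_{N_{\alpha_k}}(x_k)$, which satisfies the same trace condition as $x_k$. Expand $x_0$ and $x_n$ similarly, on one side. Each resulting product is alternating with respect to the $M_\alpha$, and each of its letters is a centered element of some $N_\alpha$ or a reduced word of some $M_\alpha$. It is therefore centered.
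\end{proof}

For a weighted algebra with $0<T(1)<\infty$, put
\[
\Ec(B)=(\overline B*\LF_\infty)^{1/T(1)}.
\]
Directly from the definition, $\Ec(B)^t\cong\Ec(t^{-1}B)$.

\begin{lemma}\label{lem:model}
Let $(B_i)_{i\in I}$ be a non-empty family of weighted algebras with $0<T(1)\le1$, and let $\kappa=\max(|I|,\aleph_0)$. Then $\Ec(B_i)\cong B_i^+*\LF_\infty$, and $\fp_i\Ec(B_i)$ is, up to isomorphism, the unique algebra of the form $N[B_i:i\in I]$ with $N\cong\LF_\kappa$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sub}(iii) and (iv), $B_i^+*\LF_\infty=N_i[B_i]$ with $N_i\cong\LF_\infty$. By (ii), its compression by $p_i$ is the ordinary free product $\overline{p_iN_ip_i}*\overline{B_i}$. This is the first assertion. The second follows from (iv) and (i).
\end{proof}

Call a II$_1$ factor $Q$ \emph{absorbing} if $Q\cong Q*\LF_\infty$. For any II$_1$ factor $Q$, Lemma \ref{lem:full} gives $(Q*\LF_\infty)^t\cong Q^t*\LF_\infty$ for $t\le1$. Applying this to $Q^t$ and $1/t$ gives it for $t>1$. So rescalings of absorbing factors are absorbing, and in particular every $\Ec(B)$ is absorbing.

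\begin{lemma}\label{lem:E}
For non-zero weighted algebras of finite trace, the following hold.
\begin{enumerate}[(i)]
\item $\Ec(eBe)\cong\Ec(B)$ if $e$ has central support one.
\item $(\fp_{i}\Ec(B_i))^t\cong\fp_{i}\Ec(t^{-1}B_i)$ for every non-empty family and every $t>0$.
\item $\Ec(B)\cong\fp_i\Ec(B_i)$ if $B=\bigoplus_iB_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) restates Lemma \ref{lem:full}.

For (ii), it suffices by symmetry to treat $t\le1$. Put $Q_i=\Ec(B_i)$, and let $C_i$ be a corner of $Q_i$ whose unit has trace $t$. Since $Q_i$ is absorbing, (i) gives $Q_i\cong\Ec(Q_i)\cong\Ec(C_i)$. By Lemma \ref{lem:model}, $\fp_iQ_i=N[C_i:i]$ with $N\cong\LF_\kappa$. After conjugating by unitaries of $N$, all the $C_i$ have the same unit $q$. Since $qNq\cong\LF_\kappa$, Lemmas \ref{lem:sub}(ii) and \ref{lem:model} yield
\[
\Big(\fp_iQ_i\Big)^t\cong\fp_i\Ec(\overline{C_i})\cong\fp_i(Q_i^t*\LF_\infty)\cong\fp_iQ_i^t.
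\]

For (iii), we may assume $T(1)=1$ by (ii). The index set is countable. Let $D$ be the atomic algebra generated by the units of the $B_i$. By Lemma \ref{lem:sub}, $B*\LF_\infty=(D*\LF_\infty)[B_i:i]$, so Lemma \ref{lem:model} applies.
\end{proof}

\begin{defi}
For a non-zero weighted algebra $B$, choose a frame $(e_i)_{i\in I}$ and set
\[
\Fc(B):=\fp_{i\in I}\Ec(e_iBe_i).
\]
Set $\Fc(0)=\LF_\infty$.
\end{defi}

\begin{thm}\label{thm:calculus}
Up to isomorphism, the II$_1$ factor $\Fc(B)$ does not depend on the frame, and depends only on the stable isomorphism class of $B$. The formulas \eqref{eq:main} hold for all $t>0$ and all non-empty families of non-zero weighted algebras. Moreover,
\begin{equation}\label{eq:ess}
\Fc(B)\cong\Fc(B_\ess)*\LF_{\kappa(B)}.
\end{equation}
\end{thm}

\begin{proof}
Let $(e_i)$ and $(f_j)$ be frames, and put $z_{ij}=z(e_i)z(f_j)$. By Lemma \ref{lem:E}(iii), we may replace them by the frames $(e_iz_{ij})$ and $(f_jz_{ij})$, both indexed by the pairs with $z_{ij}\ne0$. The projections $e_iz_{ij}$ and $f_jz_{ij}$ have equivalent subprojections of central support $z_{ij}$. By Lemma \ref{lem:E}(i), the two free products agree term by term.

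If $e$ has central support one, a frame of $eBe$ is a frame of $B$. This gives invariance under $\sim$. The rescaling formula is Lemma \ref{lem:E}(ii). The addition formula holds because a union of frames of the $B_i$ is a frame of their direct sum.

Finally, $\Fc(B)\cong\Fc(B)*\LF_{\kappa(B)}$, since every term in the definition is absorbing. Extend a frame of $B_\ess$ to a frame of $B$ by projections with separable amenable corners. Each added projection contributes a copy of $\LF_\infty$, and \eqref{eq:ess} follows.
\end{proof}

Next we show that these factors describe every tracial free product, apart from the type I algebras $\Cpx^2*\Cpx^2$. The case $z=1$ below gives \eqref{eq:allfree}.

\begin{thm}\label{thm:allfree}
Let $M=\fp_{i\in I}A_i$, where $|I|\ge2$ and the $A_i\ne\Cpx$ are tracial. If $|I|=2$, assume they are not both two-dimensional. Then there is a non-zero central projection $z\in M$ such that $M(1-z)$ is finite-dimensional or zero, and
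\[
Mz\cong\Fc\Big(\tau(z)^{-1}\bigoplus_{i\in I}A_i\Big).
\]
\end{thm}

\begin{proof}
We first show, for $I=\{1,2\}$, that $M$ is the sum of an absorbing factor $Mz$ and a finite-dimensional algebra. Choose $c\in[\frac12,1)$ bounding the traces of all minimal projections of $A_1$ and $A_2$. Decompose each $A_k$ as in Lemma \ref{lem:sub}(iii), so that $B_l=\Cpx p_l$ on the atomic summands and $\tau(p_l)<1-c$ on the diffuse ones. To do so, cut the part with diffuse center by small central projections, and write each II$_1$ factor summand as large matrices over a corner. Call the resulting atomic subalgebras $D_k$. We may arrange $\dim D_k\ge3$ unless $D_k=A_k$. Then
\[
M=N[B_l:B_l\text{ diffuse}],\qquad N=D_1*D_2.
\]
By Theorem \ref{thm:fdim} and \eqref{eq:OAI}, $N=Nz\oplus F$ with $Nz\cong\LF_\infty$. The choice of $c$ forces $p_l\le z$ for every diffuse $B_l$. So $z$ is central in $M$ and $M(1-z)=F$. By Lemmas \ref{lem:sub}(ii) and \ref{lem:model}, $Mz$ is an absorbing factor.

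For countable $I$, the same conclusion follows by grouping the $A_i$ into two free products. Theorem \ref{thm:calculus} then gives
\[
\Fc\Big(\bigoplus_iA_i\Big)\cong M*\LF_\infty\cong\Fc(M)\cong\Ec(Mz)\cong(Mz)^{1/\tau(z)},
\]
and we rescale by $\tau(z)$.

For uncountable $I$, pick centered self-adjoint $a_i\in A_i$ with $\|a_i\|_2=1$. Sorting the indices by the integer part of $\|a_i\|$, partition $I$ into countable sets $J$, each containing an infinite sequence of distinct indices along which $\|a_i\|$ is bounded. Along this sequence $\|[a_i,y]\|_2\to\sqrt2\,\|y\|_2$ for every centered $y\in\fp_{i\in J}A_i$. Indeed, equality holds eventually when $y$ lies in a finite subproduct. So $\fp_{i\in J}A_i$ is a factor, and hence is $\Fc(\bigoplus_{i\in J}A_i)$. The addition formula finishes the proof, with $z=1$.
\end{proof}

\begin{rem}\label{rem:DZ}
Formula \eqref{eq:allfree} is explicit. Given $t>0$, take a frame $(e_k)$ of $B=(\bigoplus_iA_i)_\ess$ with $T(e_k)\le t$. When $\fp_iA_i$ is a factor,
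\[
\Big(\fp_{i\in I}A_i\Big)^t\cong\LF_{\max(|I|,\aleph_0)}*\fp_k\,(t^{-1}e_kBe_k)^+.
\]
For self-symmetric $A$, Definition 3.3 of \cite{DZ} reads $\Fc_{s,r}(A)=(A^{*n}*\LF_u)^{n/s}$ for suitable $n\in\mathbb N$ and $u>1$. Self-symmetry says that $sA\oplus s'A\cong(s+s')A$ for all $s,s'>0$. Hence, by \eqref{eq:OAI} and \eqref{eq:main},
\[
\Fc_{s,r}(A)\cong\Fc\big(\tfrac snA^{\oplus n}\big)\cong\Fc(sA).
\]
\end{rem}

\section{Isomorphisms and free product decompositions of \texorpdfstring{$\Fc(B)$}{F(B)}}

Both theorems of this section rest on the next proposition. Passing to a separable free product is an idea from \cite{BDIP}, where abelian algebras are treated. The amenable case adapts the central state method of Boutonnet and Carderi \cite{BC}, in the form given to it by Ozawa \cite{Oz15} and by Boutonnet and Houdayer \cite{BH}. The treatment of infinitely many free factors in the non-amenable case follows Proposition 4.2 of \cite{HU}.

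\begin{prop}\label{prop:locate}
Let $M=\fp_{j\in J}M_j$ be any tracial free product, and let $0\ne P\subset pMp$ be nowhere full with $P=P_\ess$. Then $P\prec_MM_j$ for some $j$.
\end{prop}

\begin{proof}
Suppose not. Passing to a summand, we may assume that $P$ has diffuse center or is a II$_1$ factor with property $\Gamma$.

\emph{Step 1: a separable free product.}
Let $Q^{(0)}\subset P$ be separable and diffuse, with unit $p$. Given a separable $Q^{(n)}\subset P$, choose a separable $N^{(n)}=\fp_jN_j^{(n)}$ containing it, as in Section \ref{ss:conv}, with the $N_j^{(n)}$ increasing in $n$. For each of the countably many $j$ with $N_j^{(n)}\ne\Cpx$, choose a sequence of unitaries $u_m\in P$ such that $\|E_{M_j}(xu_my)\|_2\to0$ for all $x,y\in N^{(n)}$. Let $Q^{(n+1)}\subset P$ be any separable algebra containing these unitaries and $Q^{(n)}$. Taking closed unions, we get separable algebras $N=\fp_jN_j$ and $Q\subset P\cap N$ with
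\begin{equation}\label{eq:hull}
Q\not\prec_NN_j\qquad(j\in J).
\end{equation}
When $N_j=\Cpx$, this holds because $Q$ is diffuse.

\emph{Step 2: $P$ is amenable.}
We show $P\subset N$, which contradicts $P=P_\ess$. Let $f_k$ be the projection of $L^2(M)$ onto the closed span of the alternating words of centered letters whose first letter is in $M_k\ominus N_k$. Then
\begin{equation}\label{eq:fk}
f_kxf_k=E_{N_k}(x)f_k\qquad(x\in N).
\end{equation}
Indeed, $f_k$ commutes with $N_k$. An alternating word in $N\ominus N_k$ maps the range of $f_k$ to words beginning with a letter of some $N_j$, and these are orthogonal to that range.

The space $L^2(M)\ominus L^2(N)$ is the closed span of the elements $xwy$, where $x,y\in N$ and $w$ is an alternating word with first letter in some $M_k\ominus N_k$ and last letter in some $M_l\ominus N_l$. The last letter maps the range of $1-f_l$ into the range of $f_l$, and the remaining letters then act by concatenation. So
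\begin{equation}\label{eq:w}
w=f_kw+(1-f_k)wf_l.
\end{equation}

Compose a hypertrace of $P$ with the compression to $L^2(P)$. This gives a $P$-central state $\varphi$ on $\Bb(L^2(M))$ with $\varphi(x)=\tau(px)/\tau(p)$ for $x\in M$. Fix $k$ and a contraction $x\in N$, and put $S=xf_kx^*$. Given $m$, use \eqref{eq:hull} to choose successively unitaries $v_1,\dots,v_m\in Q$ with $\|E_{N_k}(x^*v_a^*v_bx)\|_2<1/m$ for $a\ne b$. Put $S_a=v_aSv_a^*$, so that $\varphi(S_a)=\varphi(S)$. By \eqref{eq:fk},
\[
S_aS_b=v_axE_{N_k}(x^*v_a^*v_bx)\,f_kx^*v_b^*.
\]
The Cauchy--Schwarz inequality gives $|\varphi(S_aS_b)|\le\tau(p)^{-1/2}/m$ for $a\ne b$. Therefore
\[
\varphi(S)^2\le\varphi\Big(\Big(\frac1m\sum_aS_a\Big)^2\Big)\le\frac{1+\tau(p)^{-1/2}}m,
\]
and $\varphi(S)=0$. It follows that $\varphi(xf_kZ)=\varphi(Zf_kx)=0$ for all $k$, all $x\in N$ and all bounded $Z$. For $a\in P$, centrality and \eqref{eq:w} now give
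\[
\varphi(axwy)=\varphi(xf_kwya)+\varphi(ax(1-f_k)wf_ly)=0.
\]
Thus $P$ is orthogonal to $L^2(M)\ominus L^2(N)$, as required.

\emph{Step 3: $P$ is not amenable.}
Amenability passes to closures of directed unions, so we may take $Q^{(0)}$ non-amenable. If $P$ has diffuse center, let $Q^{(0)}$ contain a diffuse unital subalgebra of that center. If $P$ is a factor with property $\Gamma$, take each $Q^{(n+1)}$ to be a factor containing a sequence of centered unitaries that asymptotically commutes with $Q^{(n)}$. This is possible because, by the Dixmier property, every separable subalgebra of $P$ lies in a separable subfactor. Then $Q$ is a separable factor with property $\Gamma$. In both cases $Q'\cap Q^\omega$ is diffuse. Cutting $Q$ by a central projection $q$, we may assume that it has no amenable summand.

Let $\mathcal S$ be the set of non-zero subalgebras $R\subset rNr$ such that $R$ has no amenable summand, $R'\cap R^\omega$ is diffuse, and $R\not\prec_NN_j$ for all $j$. It contains $Q$. It is closed under unitary conjugation and under cutting by non-zero projections of $R$ or of $R'\cap rNr$. Write $N_F=\fp_{j\in F}N_j$. If some member of $\mathcal S$ intertwines into $N_F$, then by \eqref{eq:corner} some member is contained in $N_F$. If $2\le|F|<\infty$, that member intertwines into $N_{F'}$ for a proper subset $F'$, by Theorem \ref{thm:Ioana}. By induction, no member of $\mathcal S$ intertwines into $N_F$ with $F$ finite. Applying Theorem \ref{thm:Ioana} again, every member intertwines into $N_{J\setminus F}$.

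Identify $N$ with the first copy in $N*N$, and let $\sigma$ be the isomorphism onto the second copy. For finite $F$, let $\sigma_F:N\to N*N$ be the embedding that is $\sigma$ on $N_F$ and the identity on $N_{J\setminus F}$. Let $r\in Q'\cap qNq$ be a non-zero projection, and take $e,v$ as in \eqref{eq:corner} for $Qr\prec_NN_{J\setminus F}$. Choose partial isometries $w_k\in Qr$ with $w_1=e$ and $w_k^*w_k\le e$, whose ranges are orthogonal and add up to the central support of $e$. Put
\[
\eta=\sum_k\sigma_F(w_kv^*)\,vw_k^*.
\]
Since $\sigma_F$ fixes $v(eQre)v^*$ pointwise, we have $\sigma_F(x)\eta=\eta x$ for $x\in Q$. For the same reason, $\eta^*\eta=\sum_kw_kv^*vw_k^*$ is a non-zero subprojection of $r$ in $Q'\cap qNq$, and $\eta\eta^*=\sigma_F(\eta^*\eta)$. Adding up a maximal family of such elements with orthogonal initial projections, we obtain $\eta_F\in N*N$ with $\eta_F^*\eta_F=q$ and $\sigma_F(x)\eta_F=\eta_Fx$ for $x\in Q$.

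As $F$ increases, $\|\sigma_F(x)-\sigma(x)\|_2\to0$. Hence
\[
\langle\sigma(x)\eta_Fy,\eta_F\rangle\longrightarrow\tau(xy)\qquad(x,y\in Q).
\]
The $\sigma(N)$-$N$ bimodule $L^2(N*N)$ is a multiple of the coarse bimodule. So the trivial $Q$-bimodule is weakly contained in the coarse one. Thus $Q$ is amenable, a contradiction.
\end{proof}

\begin{lemma}\label{lem:locate}
Let $M=\fp_iA_i=\fp_jM_j$. Let $e\in A_i$ be a non-zero projection such that $eA_ie$ is nowhere full and equal to its essential part. Then there are an index $j$ and a partial isometry $v\ne0$ with $v^*v\in eA_ie$ and $vA_iv^*\subset M_j$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:locate} and \eqref{eq:corner} to $eA_ie$. Theorem \ref{thm:IPP} puts $v^*v$ in $A_i$.
\end{proof}

\begin{thm}\label{thm:class}
Let $B$ and $C$ be nowhere full weighted algebras. Then $\Fc(B)\cong\Fc(C)$ if and only if $B_\ess\sim C_\ess$ and $\kappa(B)=\kappa(C)$. The fundamental group of $\Fc(B)$ is
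\[
\{t>0:\ tB_\ess\sim B_\ess\}.
\]
\end{thm}

\begin{proof}
Sufficiency is \eqref{eq:ess}. The last assertion follows from the first and the rescaling formula.

For necessity, choose a frame of $B_\ess$ with traces at most one, and call its corners $B_i$. By \eqref{eq:ess} and Lemma \ref{lem:model}, $\Fc(B)=\fp_{i\in I}A_i$, where $|I|=\kappa(B)$ and the $A_i$ are the algebras $B_i^+$ together with copies of $L\mathbb Z$. In the same way $\Fc(C)=\fp_{j\in J}M_j$, where $|J|=\kappa(C)$ and each $M_j$ is $C_j^+$ or $L\mathbb Z$. Identify the two factors and call them $M$. A \emph{link} is a non-zero partial isometry $v\in M$ such that, for some $i$ and $j$,
\[
e=v^*v\in B_i,\qquad f=vv^*\in C_j,\qquad v(eB_ie)v^*=fC_jf.
\]

We claim that every non-zero projection of $B_i$ dominates the initial projection of a link. Lemma \ref{lem:locate} gives $v$ with $e=v^*v\in B_i$ under the given projection and $vB_iv^*\subset M_j$. Since $eB_ie$ has no separable amenable summand, $M_j=C_j^+$ and $f=vv^*\in C_j$. The same lemma, in the other direction, gives $w\neq0$ with $g=w^*w\in fC_jf$ and $wC_jw^*\subset A_{i'}$ for some $i'$. The algebra $fC_jf$ is finite. So, after shrinking $g$, there are $s_1,\dots,s_n\in fC_jf$ with $s_m^*s_m=g$ such that $z=\sum_ms_ms_m^*$ is a central projection of $fC_jf$. Since $v^*zv$ commutes with $eB_ie$, it lies in $B_i$. Replacing $v$ by $zv$, we may assume $z=f$. The non-zero elements $x_m=v^*s_mw^*$ satisfy
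\[
(eB_ie)x_m\subset v^*C_jw^*\subset\sum_{l}x_l\,wC_jw^*\subset\sum_lx_lA_{i'}.
\]
By Theorem \ref{thm:IPP}, $i'=i$ and all $x_m\in A_i$. Hence $v^*C_jv\subset\sum_{l,m}x_l(wC_jw^*)x_m^*\subset A_i$, and $v$ is a link. This proves the claim. By symmetry, every non-zero projection of $C_j$ dominates the final projection of a link.

Next let $v$ and $w$ be links whose final projections are not centrally orthogonal in $\bigoplus_jC_j$. Take a non-zero partial isometry $y\in ww^*C_jvv^*$. Then $w^*yv$ conjugates a non-zero corner of some $B_i$ onto a corner of some $B_{i'}$. By Theorem \ref{thm:IPP}, $i=i'$ and $w^*yv\in B_i$. So the initial projections are not centrally orthogonal in $\bigoplus_iB_i$. The converse holds by symmetry.

Take a maximal family of links with centrally orthogonal initial projections. By the last two paragraphs, the initial projections form a frame of $\bigoplus_iB_i$ and the final projections form a frame of $\bigoplus_jC_j$. The links implement trace-preserving isomorphisms between the corresponding corners. Thus $B_\ess\sim C_\ess$.

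Finally, each $A_i$ is generated by a countable set together with countably many algebras $v^*C_jv$. So it lies in the free product of countably many $M_j$. The $A_i$ generate $M$ and no $M_j$ equals $\Cpx$, so $|J|\le\aleph_0|I|=|I|$. By symmetry $\kappa(B)=\kappa(C)$.
\end{proof}

\begin{rem}
Full corners cannot be allowed without restriction. If $B$ is a non-separable abelian tracial algebra and $C=B*\LF_\infty$, then $\Fc(B)\cong\Fc(C)$, although $B_\ess\not\sim C_\ess$.
\end{rem}

We turn to decompositions whose terms are arbitrary. Intertwining locates the pieces of $B$ inside the terms, but it does not identify the terms. For that we use a version of the Eilenberg swindle that keeps track of a family of subalgebras.

\begin{lemma}\label{lem:swindle}
Let $M=P*Q=G*X$ be tracial, where $G=\fp_{i\ge1}G_i$ and the $G_i$ are allowed to be $\Cpx$. Suppose that for each $i$ some inner automorphism of $M$ restricts to an embedding $\pi_i:G_i\to P$. Put $Y=X^{*\infty}*\LF_\infty$. Then there are an isomorphism $\theta:P*Y\to G*Y$ and unitaries $w_i\in G*Y$ such that
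\[
\theta(\pi_i(b))=w_ibw_i^*\qquad(b\in G_i).
\]
\end{lemma}

\begin{proof}
Put $G_0=\Cpx$, and consider the weighted algebras $\Dc=\bigoplus_{i\ge0}\Cpx\subset\Gc=\bigoplus_{i\ge0}G_i$. We work with weighted algebras containing $\Gc$ unitally, up to trace-preserving isomorphisms that fix $\Gc$ pointwise. Write $+$ for the free product over $\Gc$, and $\infty\mathcal R$ for the sum of countably many copies of $\mathcal R$. Countable sums are associative and commutative.

For a tracial algebra $R$ with unital trace-preserving embeddings of the $G_i$, let $\widehat R=R\,\overline\otimes\,\Bb(\ell^2)$, with $G_i$ placed in the $(i,i)$ entry. Conjugating each embedding by a unitary of $R$ does not change the class of $\widehat R$, since it amounts to conjugating by a diagonal unitary. For a tracial algebra $Z$, let $[Z]=Z\oplus\bigoplus_{i\ge1}G_i$. Clearly $\infty[Z]=[Z^{*\infty}]$. We claim that
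\begin{equation}\label{eq:hat}
\widehat R+[Z]=\widehat{R*Z},\qquad \widehat R+\infty\widehat G=\widehat{R*\LF_\infty}.
\end{equation}

For the first identity, realize $[Z]$ in $\widehat{R*Z}$ as the algebra generated by $\Gc$ and $Z\otimes e_{00}$. Together with $\widehat R$ it generates everything. The elements of $[Z]\ominus\Gc$ are the $z\otimes e_{00}$ with $z$ centered, and every element of $\widehat R\ominus\Gc$ has a centered $(0,0)$ entry. So all entries of an alternating product involving some $z$ are orthogonal to $R$. This proves freeness over $\Gc$.

For the second, note first that $\widehat G=\Gc*_\Dc\Bb(\ell^2)$. Indeed, consider a non-zero alternating product of off-diagonal matrix units and elements $b\otimes e_{ii}$ with $b\in G_i$ centered. Consecutive $b$'s come from different $G_i$, so the product has expectation zero onto $\Dc$. By Section \ref{ss:afp}(a), $\widehat R+\infty\widehat G$ is then the free product over $\Dc$ of $\widehat R$ and countably many copies of $\Bb(\ell^2)$.

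To realize this free product, take free Haar unitaries $u_{n,i}$ ($n\ge1$, $i\ge0$) that are free from $R$. Let the $n$-th copy have matrix units $u_{n,i}u_{n,j}^*\otimes e_{ij}$. Consider a non-zero alternating product of such units with $i\ne j$ and of elements $x\otimes e_{ij}$, where $x\in R$ is centered if $i=j$. In its entry no Haar generator is adjacent to its inverse, and $u_{n,j}^*xu_{n,j}$ occurs only with $x$ centered. So the entry is centered as soon as a Haar generator occurs, which proves freeness over $\Dc$. The algebra generated is $\widehat{R*L}$, where $L=W^*(u_{n,i}u_{n,0}^*:n,i\ge1)\cong\LF_\infty$. This proves \eqref{eq:hat}.

The hypothesis now reads $\widehat P+[Q]=\widehat M=\widehat G+[X]$. So $W=\infty\widehat M$ satisfies
\[
\widehat P+W=W=\widehat G+W.
\]
Also $W=\infty\widehat G+[X^{*\infty}]$, so \eqref{eq:hat} gives $\widehat R+W=\widehat{R*Y}$ for every $R$. We obtain an isomorphism $\Theta:\widehat{P*Y}\to\widehat{G*Y}$ fixing $\Gc$. Let $\theta$ be its restriction to the $(0,0)$ corner, and define $w_i$ by $\Theta(1\otimes e_{0i})=w_i\otimes e_{0i}$. These have the required properties.
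\end{proof}

\begin{thm}\label{thm:converse}
Let $B$ be an amenable weighted algebra with $\sigma$-finite center. Suppose $\Fc(B)\cong\fp_{j\in J}P_j$, where the $P_j\ne\Cpx$ are arbitrary tracial algebras. Then $J$ is countable, and there are central projections $z_j\in B$, possibly zero, with $\sum_jz_j=1$ and
\[
P_j*\LF_\infty\cong\Fc(Bz_j)\qquad(j\in J).
\]
\end{thm}

\begin{proof}
By \eqref{eq:ess} we may assume $B=B_\ess$. Write $M=\Fc(B)=\LF_\infty*\fp_iB_i^+$, where the $B_i$ are the corners of a countable frame. By Lemma \ref{lem:locate} and maximality, each $B_i$ has a frame, necessarily countable, of projections $v^*v$ with $vB_iv^*$ contained in some $P_j$. As at the end of the proof of Theorem \ref{thm:class}, it follows that $J$ is countable. Since $M$ is absorbing, we may therefore replace each $P_j$ by $P_j*\LF_\infty$ from the start, and assume that the $P_j$ are II$_1$ factors.

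Let $e=v^*v$ belong to one of these frames, with $vB_iv^*\subset P_j$, and let $C$ be the summand of $B_i$ cut out by the central support of $e$. Choose partial isometries $y_m\in C$ with $y_m^*y_m\le e$ and $\sum_my_my_m^*=1_C$. Since $P_j$ is a II$_1$ factor, it contains partial isometries $s_m$ with orthogonal ranges and $s_m^*s_m=vy_m^*y_mv^*$. Any unitary of $M$ extending $\sum_ms_mvy_m^*$ conjugates $C$ into $P_j$.

List all these summands as $(C_k)_{k\in K}$. Their units form a frame of $B$. By Lemma \ref{lem:sub}(iii) and (iv), both $M$ and $\LF_\infty*\fp_kC_k^+$ have the form $N[C_k:k\in K]$ with $N\cong\LF_\infty$. By Lemma \ref{lem:sub}(i), we may therefore write
\[
M=\LF_\infty*\fp_{k\in K}C_k^+,
\]
where for each $k$ there is a unitary $u_k\in M$ such that $\pi_k=\operatorname{Ad}u_k$ maps $C_k^+$ into some $P_{j(k)}$. Put $K_j=\{k:j(k)=j\}$, and let $z_j$ be the sum of the central supports in $B$ of the $1_{C_k}$ with $k\in K_j$.

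Choose separable subalgebras $P_j^0\subset P_j$ whose free product contains the displayed copy of $\LF_\infty$ and all the $u_k$. Let $\widetilde P_j\subset P_j$ be generated by $P_j^0$ and the $\pi_k(C_k^+)$ with $k\in K_j$. Then $\fp_j\widetilde P_j=M$, and applying $E_{P_j}$ shows that $\widetilde P_j=P_j$.

Fix $j$, and apply Lemma \ref{lem:swindle} with
\[
P=P_j,\qquad G=\fp_{k\in K_j}C_k^+,\qquad X=\LF_\infty*\fp_{k\notin K_j}C_k^+.
\]
We get $\theta:P*Y\to G*Y$ and unitaries $w_k$. Here $Y=\LF_\infty*\fp_nY_n$ for countably many amenable algebras $Y_n$. Call a subalgebra of $Y$ \emph{small} if it has the form $\LF_\infty*\fp_nZ_n$ with separable $Z_n\subset Y_n$. Small subalgebras are isomorphic to $\LF_\infty$. Every countable subset of $P*Y$ lies in $P*Z$ for some small $Z$, and likewise for $G*Y$.

Choose a small $Z^{(0)}$ such that $G*Z^{(0)}$ contains $\theta(P_j^0)$ and the $w_k$, and $P*Z^{(0)}$ contains the $\theta^{-1}(w_k)$. Recursively choose small $Z^{(m+1)}\supset Z^{(m)}$ with
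\[
\theta(Z^{(m)})\subset G*Z^{(m+1)},\qquad\theta^{-1}(Z^{(m)})\subset P*Z^{(m+1)}.
\]
Their closed union $Z$ is small. For $k\in K_j$ and $b\in C_k^+$ we have
\[
\theta(\pi_k(b))=w_kbw_k^*\in G*Z,\qquad
\theta^{-1}(b)=\theta^{-1}(w_k)^*\pi_k(b)\,\theta^{-1}(w_k)\in P*Z.
\]
Since $P=\widetilde P_j$, it follows that $\theta(P*Z)=G*Z$. Thus $P_j*\LF_\infty\cong G*\LF_\infty\cong\Fc(Bz_j)$.
\end{proof}

\begin{rem}
Some stabilization is needed in Theorem \ref{thm:converse}, since $P_j$ may be amenable. We have not determined whether it can be dropped when $P_j$ is a non-amenable factor, nor whether the theorem extends to all nowhere full $B$ with $\sigma$-finite center.
\end{rem}

\section{More results and applications}

We first classify the family of \cite{DZ} and determine when formulas like \eqref{eq:DZ} can hold.

\begin{thm}\label{thm:DZ}
\begin{enumerate}[(i)]
\item For self-symmetric $A_1$ and $A_2$,
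\[
\Fc_{s_1,r_1}(A_1)\cong\Fc_{s_2,r_2}(A_2)\quad\Longleftrightarrow\quad s_1(A_1)_\ess\sim s_2(A_2)_\ess.
\]
\item Let $A$ be a nowhere full tracial algebra. There are II$_1$ factors $(F_s)_{s>0}$ with $F_1\cong A*\LF_\infty$, $(F_s)^t\cong F_{s/t}$ and $F_s*F_{s'}\cong F_{s+s'}$ if and only if
\[
A_\ess\sim tA_\ess\oplus(1-t)A_\ess\qquad(0<t<1).
\]
\item Let $A=L\mathbb Z\,\overline\otimes\,Q$, where $Q$ is a separable non-amenable II$_1$ factor. If $Q$ has trivial fundamental group, then $\Fc_{s,r}(A)$ determines $s$. Otherwise all the $\Fc_{s,r}(A)$ are isomorphic.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) is Theorem \ref{thm:class} with Remark \ref{rem:DZ}. In (ii), the first two conditions say that $F_s\cong\Fc(sA)$. The third then reads $\Fc(sA\oplus s'A)\cong\Fc((s+s')A)$, and Theorem \ref{thm:class} applies.

In (iii) we have $A=A_\ess$. If $sA\sim s'A$, some automorphism of $L^\infty[0,1]\,\overline\otimes\,Q\,\overline\otimes\,\Bb(\ell^2)$ scales the trace by $s/s'$. It disintegrates into a non-singular transformation of $[0,1]$ and a field of automorphisms of $Q\,\overline\otimes\,\Bb(\ell^2)$. If $Q$ has trivial fundamental group, the latter preserve the trace. The transformation then multiplies Lebesgue measure by a constant, which must be one, so $s=s'$. Otherwise, given $s$, choose $c$ in the fundamental group of $Q$ with $c^{-1}<s<c$, and write $s=tc+(1-t)c^{-1}$. Then
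\[
sA\cong tcA\oplus(1-t)c^{-1}A\sim tA\oplus(1-t)A\cong A.\qedhere
\]
\end{proof}

For abelian algebras the invariant is numerical. For an infinite cardinal $\lambda$, an abelian tracial algebra is \emph{$\lambda$-homogeneous} if the $L^2$-space of each non-zero corner has dimension $\lambda$. By Maharam's theorem (see Section 2.6 of \cite{DZ}), the diffuse part of an abelian tracial algebra is the direct sum of its homogeneous parts, and a $\lambda$-homogeneous algebra with a finite trace is determined by $\lambda$ and the total mass.

Given abelian tracial algebras $(A_i)_{i\in I}$, let $m_\lambda$ be the sum over $i$ of the masses of their $\lambda$-homogeneous parts. If this sum diverges, let $m_\lambda$ be the cardinal number of its non-zero terms, and put $m_\lambda/t=m_\lambda$.

\begin{thm}\label{thm:abelian}
Let $M=\fp_{i\in I}A_i$ and $M'=\fp_{i\in I'}A_i'$ be factors, each a free product of two or more abelian tracial algebras different from $\Cpx$. Then $M^t\cong M'$ if and only if
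\[
m_\lambda/t=m_\lambda'\ \text{ for all uncountable }\lambda,\quad\text{and}\quad\max(|I|,\aleph_0)=\max(|I'|,\aleph_0).
\]
The fundamental group of $M$ is trivial if $m_\lambda$ is finite and non-zero for some uncountable $\lambda$. Otherwise it is $\mathbb R_+^*$.
\end{thm}

\begin{proof}
The essential part of $\bigoplus_iA_i$ is the sum of the $\lambda$-homogeneous parts with $\lambda$ uncountable. For abelian algebras, $\sim$ is trace-preserving isomorphism, which preserves each $m_\lambda$. Conversely, $m_\lambda$ determines the sum of the $\lambda$-homogeneous parts. For finite $m_\lambda$ this is Maharam's theorem. For infinite $m_\lambda$, group the terms into countable divergent series and cut the result into $m_\lambda$ pieces of mass one. Now apply \eqref{eq:allfree} and Theorem \ref{thm:class}.
\end{proof}

\begin{rem}
The sans-rank of \cite{BDIP} is the single quantity $\sum_{\lambda>\aleph_0}m_\lambda$, so it is not a complete invariant. If $A$ is abelian and $\lambda$-homogeneous, Theorem \ref{thm:converse} takes a simple form. Whenever $\Fc_{s,r}(A)\cong P_1*P_2$, there are $s_1,s_2\ge0$ with $s_1+s_2=s$ and $P_k*\LF_\infty\cong\Fc_{s_k,\infty}(A)$, where $\Fc_{0,\infty}(A)$ means $\LF_\infty$.
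\end{rem}

Finally, we show that the result of \cite{DZ} on the fundamental group of $A^{*\infty}$ does not extend to all amenable $A$. We need an amenable II$_1$ factor with trivial fundamental group. Farah and Hirshberg \cite{FH} proved that the existence of such a factor, with several further properties, is consistent with ZFC. The following example needs no extra axiom.

\begin{prop}\label{prop:affine}
Let $K$ be an uncountable field and let $\Gamma=K\rtimes K^\times$ be its affine group, taken discrete. The amenable II$_1$ factor $P=L\Gamma$ has trivial fundamental group.
\end{prop}

\begin{proof}
The group $\Gamma$ is solvable and has infinite conjugacy classes. The algebra $C=L(K)$ is a Cartan subalgebra of $P$. Since $K^\times$ is malnormal and uncountable, $D=L(K^\times)$ is a singular masa with no separable summand. We show that every singular masa $A\subset pPp$ with no separable summand satisfies $A\prec_PD$. This says that $\{D\}$ represents the sans-core of $P$ in the sense of \cite{BDIP}, so that $P$ has sans-rank one. By Proposition 2.12 of \cite{BDIP}, $P^t$ has sans-rank $1/t$, and the result follows.

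Suppose $A\not\prec_PD$. We also have $A\not\prec_PC$. Otherwise a corner of the singular masa $A$ would be unitarily conjugate to a corner of the Cartan subalgebra $C$, by Popa's conjugacy criterion (Theorem 2.2 of \cite{BDIP}). A single net witnesses both relations, as one sees by embedding $A$ diagonally in $P\oplus P\supset C\oplus D$. Arguing as in Step 1 of Proposition \ref{prop:locate}, we find a countable subfield $K_0$, with affine group $\Gamma_0$ and $P_0=L\Gamma_0$, and unitaries $u_n$ of $A$ lying in $P_0$, such that
\[
\|E_C(xu_ny)\|_2+\|E_D(xu_ny)\|_2\to0\qquad(x,y\in P_0).
\]

Let $g(\xi)=a\xi+b$ lie outside $\Gamma_0$. An element $k(\xi)=c\xi+d$ of $\Gamma_0$ belongs to $H=\Gamma_0\cap g^{-1}\Gamma_0g$ exactly when $ad+b(1-c)\in K_0$. This confines $(d,1-c)$ to a proper subspace of $K_0^2$. So $H$ consists of translations or fixes a point of $K_0$. In other words, $H$ lies in $K$ or in a $\Gamma_0$-conjugate of $K^\times$. For $h\in\Gamma$, the set $\{k\in\Gamma_0:gkh\in\Gamma_0\}$ is empty or a coset of $H$. Therefore $\|E_{P_0}(gu_nh)\|_2\to0$. By approximation, $\|E_{P_0}(x^*u_nx)\|_2\to0$ for all $x\in P\ominus P_0$.

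For $y\in A$, the element $x=y-E_{P_0}(y)\in pPp$ commutes with every $u_n$. Hence $E_{P_0}(x^*x)=0$ and $x=0$. So $A\subset P_0$ is separable, a contradiction.
\end{proof}

\begin{thm}
Every subgroup $\Lambda$ of $\mathbb R_+^*$ is the fundamental group of a free product of amenable II$_1$ factors. If $\Lambda$ is countable, it is the fundamental group of $A^{*\infty}$ for some diffuse amenable tracial algebra $A$.
\end{thm}

\begin{proof}
Let $P$ be as in Proposition \ref{prop:affine}. Then $P^a\sim a^{-1}P$, and $aP\sim bP$ only if $a=b$. Let $B=\bigoplus_{g\in\Lambda}(gP)^{\oplus\infty}$, which is amenable and equal to $B_\ess$. A stable isomorphism matches the factor summands bijectively, so $tB\sim B$ exactly when $t\in\Lambda$. By Theorem \ref{thm:class}, $\Fc(B)$ has fundamental group $\Lambda$. By \eqref{eq:allfree}, $\Fc(B)\cong\fp_{g\in\Lambda}(P^{1/g})^{*\infty}$.

If $\Lambda$ is countable, choose $c_g>0$ with $\sum_gc_g=1$ and put $A=\bigoplus_{g}c_gP^{c_g/g}$. Then $A\sim\bigoplus_ggP$, and therefore $A^{*\infty}\cong\Fc(B)$.
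\end{proof}

\end{document}
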